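\documentclass{llncs}

\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Oh}[1]{\ensuremath{\mathcal{O}(#1)}}
\newcommand{\etal}{\emph{et al.}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\TT}{\mathcal{T}}

\renewenvironment{proof}
{\noindent{\bf Proof:}}{\hspace*{\fill}$\Box$\par\vspace{2mm}}

\begin{document}
\title{Graphs with Few Crossings per Edge\\ Have Bounded Stack-Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Dujmovi\'c and Frati used layered separators to prove that, for fixed $g$ and $k$, an $n$-vertex graph drawn on a surface of Euler genus $g$ with at most $k$ crossings per edge has stack-number \Oh{\log n}. Whether any dependence on $n$ is needed has remained open, even for $2$-planar graphs. We show that it is not: the stack-number of these graphs is \Oh{q\log q}, where $q=(g+1)(k+2)$. In particular, $k$-planar graphs have stack-number \Oh{k\log k}. We also obtain bounds independent of $n$ for map graphs, and for fixed powers of bounded-degree graphs, on any fixed surface. All these results follow from one theorem about graphs whose edges can be routed along short paths, with low congestion, in a graph of bounded genus.
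\end{abstract}

\section{Introduction} \label{se:introduction}

Let $\sigma$ be a total order of the vertices of a graph $G$. Edges $vw$ and $xy$ \emph{cross} in $\sigma$ if $v<_\sigma x<_\sigma w<_\sigma y$. A set of pairwise non-crossing edges is a \emph{stack}, and a set of pairwise crossing edges is a \emph{twist}. The \emph{stack-number} of $G$, also known as its \emph{book thickness} or \emph{page number}, is the least number of stacks into which $E(G)$ can be partitioned, over all choices of $\sigma$. It is at most $4$ for planar graphs~\cite{Yannakakis}, it is \Oh{\sqrt g} for graphs of genus $g\geq 1$~\cite{Malitz}, and it is bounded on each proper minor-closed class~\cite{Blankenship}.

To go beyond minor-closed classes, Dujmovi\'c and Frati~\cite{DF} turned to layered separators. A \emph{layering} partitions the vertices into a sequence of layers so that each edge lies within one layer or two consecutive layers. A graph has \emph{layered $\ell$-separators} if, for some layering, each subgraph $G'$ can be broken into components with at most $|V(G')|/2$ vertices by deleting at most $\ell$ vertices per layer. Dujmovi\'c and Frati proved that such a graph on $n$ vertices has stack-number at most $5\ell\log_2 n$, and deduced \Oh{\log n} bounds for graphs with few crossings per edge and for map graphs.

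In this note we remove the dependence on $n$ from both results. This cannot be done for all graphs with layered separators, and we claim no new bound in that generality: strong products of a tree and a path have layered $1$-separators, and Leung~\cite{Leung} showed that their stack-number is unbounded. We use instead the following structure, which is a variant of the \emph{shortcut systems} of Dujmovi\'c, Morin, and Wood~\cite{DMW} (see also~\cite{HW}).

Let $r\geq 2$ and $c\geq 1$ be integers, and let $G$ and $H$ be graphs with $V(G)\subseteq V(H)$. Suppose that each edge $vw$ of $G$ is assigned a path in $H$ from $v$ to $w$, called its \emph{route}, with at least $2$ and at most $r$ edges. The \emph{star} $S(v)$ of a vertex $v$ of $G$ consists of $v$ and the internal vertices of the routes of the edges incident to $v$. The assignment is an \emph{$(r,c)$-routing of $G$ in $H$} if each vertex of $H$ is in at most $c$ stars. The degrees in $G$ and $H$ are not restricted. Our main result is the following.

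\begin{theorem} \label{th:main}
Let $G$ have an $(r,c)$-routing in a graph of Euler genus at most $g$, and let $q=(g+1)rc$. Then $G$ has a vertex ordering in which every twist has at most $5000\,q$ edges. Consequently, $G$ has stack-number \Oh{q\log q}.
\end{theorem}

We have not tried to optimize the constant. The second statement follows from the first in a standard way. For a fixed vertex ordering, the crossing relation defines a circle graph on $E(G)$, whose cliques are the twists and whose independent sets are the stacks. Davies~\cite{Davies} proved that a circle graph with clique number at most $\omega$, where $\omega\geq 2$, has chromatic number at most $2\omega\log_2\omega+2\omega\log_2\log_2\omega+10\omega$.

Our first application is to \emph{$(g,k)$-planar graphs}, which have a drawing on a surface of Euler genus at most $g$ where no edge is crossed more than $k$ times. As usual, no edge crosses itself and no three edges cross at one point. The case $g=0$ gives the \emph{$k$-planar graphs}. Constant bounds on the stack-number are known for $1$-planar graphs~\cite{ABK,BBKR}. They are also known when the uncrossed edges of a drawing in the plane form a simple biconnected spanning subgraph with faces of bounded size, as happens for optimal $2$-planar graphs~\cite{Framed,Brandenburg}. In general, $(g,k)$-planar graphs have layered $(4g+6)(k+1)$-separators~\cite{DEW}, so the result of~\cite{DF} gives \Oh{(g+1)(k+1)\log n} stacks. To our knowledge this was the best bound available for $k\geq 2$, up to a constant factor. Dujmovi\'c, Morin, and Yelle~\cite{DMY}, who bounded the stack-number in terms of layered pathwidth, record the question of whether $k$-planar graphs have bounded stack-number.

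Given a $(g,k)$-planar drawing of $G$, place a new vertex at each crossing and one further vertex in the interior of each edge of $G$. This produces a graph $H$ of Euler genus at most $g$, and the edges of $G$ trace a $(k+2,4)$-routing in $H$. Theorem~\ref{th:main} therefore answers the question.

\begin{corollary} \label{cor:gk}
Every $(g,k)$-planar graph has stack-number \Oh{q\log q}, where $q=(g+1)(k+2)$. In particular, for $k\geq2$, every $k$-planar graph has stack-number \Oh{k\log k}.
\end{corollary}

A polynomial dependence on $k$ is unavoidable, since $K_n$ is $n^2$-planar and has stack-number $\lceil n/2\rceil$ for $n\geq 4$~\cite{BK}.

Our second application is to \emph{$(g,d)$-map graphs}. Take a graph $F$ embedded on a surface of Euler genus at most $g$, together with a set of its faces, the \emph{nations}, no more than $d$ of which meet at any vertex. The associated map graph has a vertex for each nation, and two nations are adjacent if they meet at a vertex of $F$. For $g=0$, Bekos~\etal~\cite{Framed} and Brandenburg~\cite{Brandenburg} proved that \Oh{d} stacks suffice. For general $g$ and $d$, we know of no asymptotic improvement on the \Oh{\log n} bound of~\cite{DF}. The incidence graph between the nations and the vertices of $F$ has Euler genus at most $g$. Routing each edge through a vertex at which its two nations meet gives a $(2,d)$-routing in this graph, and we obtain the following.

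\begin{corollary} \label{cor:gd}
Every $(g,d)$-map graph has stack-number \Oh{q\log q}, where $q=2(g+1)d$.
\end{corollary}

Finally, the \emph{$p$-th power} of a graph $F$ joins all pairs of vertices at distance at most $p$. Subdivide each edge of $F$ once, and route the edges of the power along shortest paths. This is a $(2p,c)$-routing in which $c$ depends only on $p$ and on the maximum degree of $F$.

\begin{corollary} \label{cor:power}
For fixed $g$, $\Delta$, and $p$, the $p$-th powers of the graphs with Euler genus at most $g$ and maximum degree at most $\Delta$ have bounded stack-number.
\end{corollary}

Several ingredients of our proof are known. Nesting the levels of a plane graph inside one another, in alternating directions, is the scheme used by Yannakakis~\cite{Yannakakis}; directions also alternate between layers in~\cite{DF}. Our separators are pairs of root paths in a breadth-first search (BFS) tree, as in the work of Lipton and Tarjan~\cite{LT}. For surfaces we use a tree--cotree decomposition~\cite{Eppstein}, we restore the BFS layering after cutting as Dujmovi\'c~\etal~\cite{DJMMUW} do, and we arrange a few pieces layer by layer as in~\cite{DF}.

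The new ingredient is the way vertices are grouped. We do not recurse on balanced separators. We divide the BFS layers into bands, and split each band along \emph{all} the separators that end above or just below its top. Each vertex is then assigned to the smallest region that contains its whole star. These separators do not reach the next band, and so the resulting groups form a tree along which they can be nested.

\section{Proof of Theorem \ref{th:main}}

Fix an $(r,c)$-routing of $G$ in $H$, and let $N=6rc$. We assume that $H$ is connected, since orderings for its components can be concatenated. A set $X\subseteq V(H)$ is \emph{connected} if $H[X]$ is connected. For an edge $e=vw$ of $G$, let $S(e)=S(v)\cup S(w)$. Each star $S(v)$ is connected and lies within distance $r-1$ of $v$. The stars of adjacent vertices intersect, because every route has an internal vertex. Thus $S(e)$ is a connected set that contains the route of $e$.

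We first suppose that $H$ is a plane graph. Surfaces are treated at the end of the section.

\medskip
{\bf Intervals and separators.} Let $T$ be a BFS tree of $H$ with root $s$, and let $\dep(u)$ be the \emph{depth} of a vertex $u$ in $T$. A \emph{root path} is the vertex set of a path of $T$ that starts at $s$; it has at most one vertex of each depth.

Walk once around $T$ in the plane, starting and ending at $s$. For each vertex $u$ of $H$, record the time at which the walk first arrives at $u$ and the time at which it last leaves $u$. Let $J(u)$ be the closed interval between these two times, and let $\pos(u)=\min J(u)$. For each \emph{non-tree edge} $f\in E(H)\setminus E(T)$, record the two times at which the walk passes an end of $f$, and let $I(f)$ be the closed interval between them. We take all recorded times to be distinct. Let $I_\infty$ be a closed interval with all these times in its interior, and let $\II$ consist of $I_\infty$ and all the intervals $I(f)$.

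Two intervals $J(u)$ and $J(u')$ are nested if one of $u,u'$ is an ancestor of the other, and are disjoint otherwise. Hence, for every real number $\alpha$, the set
\[ A(\alpha)=\{u\in V(H):\alpha\in J(u)\} \]
is empty or a root path. Contracting $T$ turns the non-tree edges into non-crossing loops, so any two intervals in $\II$ are also nested or disjoint. As their endpoints are distinct, we have the following.
\begin{equation} \label{eq:laminar}
\text{If $I,I'\in\II$ intersect and $\min I\leq \min I'$, then $I'\subseteq I$.}
\end{equation}

For a non-tree edge $f$, let $C(f)=A(\min I(f))\cup A(\max I(f))$. This is the union of the root paths to the two ends of $f$. We say that a set $X\subseteq V(H)$ \emph{touches} an interval $I$ if $J(u)\cap I\neq\emptyset$ for some $u\in X$, and that $I$ \emph{encloses} $X$ if $J(u)\subseteq I$ for all $u\in X$. Since recorded times are distinct, every vertex of $C(f)$ touches $I(f)$ and is not enclosed by it.

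\begin{lemma} \label{le:separation}
Let $X\subseteq V(H)$ be connected.
\begin{enumerate}
\item[(a)] If $f$ is a non-tree edge and $X$ touches $I(f)$ and avoids $C(f)$, then $I(f)$ encloses $X$.
\item[(b)] If $X$ avoids $A(\alpha)$ and $\pos(u)\leq\alpha\leq\pos(u')$ for some $u,u'\in X$, then $\alpha\in I(f)$ for some non-tree edge $f$ with both ends in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $u\in X$, the interval $J(u)$ contains no endpoint of $I(f)$. So it either lies in the interior of $I(f)$ or is disjoint from $I(f)$. A tree edge cannot join vertices of the two kinds, because its ends have nested intervals. A non-tree edge $f'$ cannot do so either, because $I(f')$ and $I(f)$ would be neither nested nor disjoint. Since $X$ is connected, all its vertices are of the first kind.

(b) The interval of each vertex of $X$ lies entirely to the left or entirely to the right of $\alpha$, and $u$ and $u'$ show that both cases occur. Some edge $f$ of $H[X]$ joins vertices of the two kinds. It is a non-tree edge, and $\alpha\in I(f)$.
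\end{proof}

\begin{lemma} \label{le:neighbour}
Let $vw\in E(G)$ and let $I\in\II$ enclose $S(w)$. If $\pos(v)<\min I$, then $[\pos(v),\min I]\subseteq J(v)$. Otherwise, $[\min I,\pos(v)]\subseteq I$.
\end{lemma}

\begin{proof}
It suffices to show that $J(v)$ intersects $I$. This is clear for $I=I_\infty$, so let $I=I(f)$. It is also clear if $v\in C(f)$. If $v\notin C(f)$, then the connected set $S(w)\cup\{v\}$ avoids $C(f)$, and $I$ encloses it by Lemma~\ref{le:separation}(a).
\end{proof}

For $j\geq 0$, \emph{band} $j$ is the set of vertices $v$ of $G$ with $3rj\leq\dep(v)<3r(j+1)$. The depths of the endpoints of an edge of $G$ differ by at most $r$, so they lie in one band or in two consecutive bands. An edge of $G$ is a \emph{$j$-edge} if the larger of the band indices of its endpoints is $j$. For every $j$-edge $e$,
\begin{equation} \label{eq:range}
3rj-2r<\dep(u)<3rj+4r \qquad\text{for all } u\in S(e).
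\end{equation}
An edge $e$ of $G$ \emph{straddles} an interval $I\in\II$ if $S(e)$ touches $I$ and is not enclosed by $I$. We bound the size of twists with the next lemma; note that every twist is a matching.

\begin{lemma} \label{le:count}
Let $M$ be a matching of $j$-edges. Any root path meets $S(e)$ for at most $N$ edges $e\in M$. Any interval in $\II$ is straddled by at most $2N$ edges of $M$.
\end{lemma}

\begin{proof}
A root path has fewer than $6r$ vertices in the range of depths~(\ref{eq:range}). Each of them lies in at most $c$ stars, and hence in $S(e)$ for at most $c$ edges $e\in M$. This proves the first statement. No edge straddles $I_\infty$. If $e$ straddles $I(f)$, then by Lemma~\ref{le:separation}(a) the set $S(e)$ meets $C(f)$, which is a union of two root paths.
\end{proof}

We also need an elementary fact about real numbers.
\begin{equation} \label{eq:helly}
\parbox{0.85\textwidth}{If $a_1\leq\dots\leq a_t$ and $b_1\geq\dots\geq b_t$, then some number $\alpha$ lies in the closed interval between $a_i$ and $b_i$ for every $i$.}
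\end{equation}
Indeed, none of these intervals lies strictly to the left of another, so the largest of their left endpoints belongs to all of them.

\medskip
{\bf Planar construction.} Let $\II_0=\{I_\infty\}$. For $j\geq 1$, let $\II_j$ consist of $I_\infty$ and the intervals $I(f)$ such that both ends of $f$ have depth less than $3rj+r$. Then $\II_0\subseteq\II_1\subseteq\cdots$. For a non-empty set $X\subseteq V(H)$, the intervals of $\II_j$ that enclose $X$ form a non-empty chain; let $h_j(X)$ be the smallest one. If $I(f)\in\II_j$, then all vertices of $C(f)$ have depth less than $3rj+r$. Lemma~\ref{le:separation}(a) thus gives the following.
\begin{equation} \label{eq:deep}
\parbox{0.85\textwidth}{If $X$ is connected and all its vertices have depth at least $3rj+r$, then $h_j(X')=h_j(X)$ for every non-empty $X'\subseteq X$.}
\end{equation}

We define a rooted tree $\TT$. Its \emph{nodes} are the pairs $(j,I)$ with $I\in\II_j$ and $0\leq 3rj\leq \max_{u\in V(H)}\dep(u)$, and $j$ is the \emph{level} of $(j,I)$. The root is $(0,I_\infty)$. For $j\geq 1$, the parent of $(j,I)$ is $(j-1,I')$, where $I'$ is the smallest interval of $\II_{j-1}$ with $I\subseteq I'$. An interval of $\II_{j-1}\subseteq\II_j$ encloses a set $X$ if and only if it contains $h_j(X)$. Therefore
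\begin{equation} \label{eq:parent}
\text{the parent of $(j,h_j(X))$ is $(j-1,h_{j-1}(X))$.}
\end{equation}
The \emph{node of} a vertex $v$ in band $j$ is $(j,h_j(S(v)))$. The \emph{block} $B(x)$ of a node $x$ is the set of vertices of $G$ whose node is $x$. A block may be empty.

Consider a $j$-edge $e=vw$. If $j=0$, then $v$ and $w$ are both in the block of the root. If $j\geq 1$, then by~(\ref{eq:range}) every vertex of $S(e)$ has depth greater than $3r(j-1)+r$, and so $h_{j-1}(S(v))=h_{j-1}(S(w))$ by~(\ref{eq:deep}). By~(\ref{eq:parent}), the edge $e$ is of one of three types, each with an associated node $x$ that we call the \emph{host} of $e$:
\begin{itemize}
\item an \emph{intra-block edge} has both endpoints in $B(x)$;
\item a \emph{parent--child edge} joins $B(x)$ to the block of a child of $x$;
\item a \emph{sibling edge} joins the blocks of two distinct children of $x$.
\end{itemize}

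For each node $x$ we now define, from the leaves up, an ordering $\sigma(x)$ of the vertices in the blocks of $x$ and its descendants. Let $j$ be the level of $x$. Give each vertex $v\in B(x)$ the key $\pos(v)$, and give each child $(j+1,I)$ of $x$ the key $\min I$. These keys are distinct. Sort the vertices and the children together, by increasing key if $j$ is even and by decreasing key if $j$ is odd. Then replace each child $y$ by $\sigma(y)$.

Let $\sigma$ be the ordering obtained at the root. Every $\sigma(x)$ is a consecutive part of $\sigma$. The case $g=0$ of Theorem~\ref{th:main} follows from the next lemma.

\begin{lemma} \label{le:planar}
Every twist of $G$ in $\sigma$ has at most $47N$ edges.
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be edges with hosts $x$ and $y$. The endpoints of $e$ lie in $\sigma(x)$ and those of $e'$ lie in $\sigma(y)$. If neither host is an ancestor of the other, then $\sigma(x)$ and $\sigma(y)$ are disjoint, and the edges do not cross. If $y$ is a descendant of $x$ at least two levels below it, then $e$ has no endpoint in $\sigma(y)$, and again the edges do not cross. So the hosts of crossing edges are equal or adjacent in $\TT$, and the edges of a twist have at most two hosts in total.

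We show that a twist whose edges all have the same host $x$ contains at most $12N+2$ intra-block edges, $6N$ parent--child edges, and $5N$ sibling edges. This gives the bound $2(23N+2)\leq 47N$.

Edges of one type with host $x$ are $j$-edges for the same $j$, so Lemma~\ref{le:count} applies to them. Reversing $\sigma$ preserves twists and exchanges the two sorting directions. We may therefore assume that keys are sorted increasingly at $x$ and decreasingly at its children.

\smallskip
{\em Intra-block edges.} Let $e_i=v_iw_i$, for $i=1,\dots,t$, be a twist of such edges, with
\[ \pos(v_1)<\dots<\pos(v_t)<\pos(w_1)<\dots<\pos(w_t). \]
Let $m=\lceil t/2\rceil$, $\alpha=\pos(v_m)$, and $\beta=\pos(w_m)$. Let $I(f^-)$ be the largest interval of $\II$ that contains $\alpha$ but not $\beta$, and let $I(f^+)$ be the largest one that contains $\beta$ but not $\alpha$. If either does not exist, omit it from what follows. These two intervals are not nested, so they are disjoint. The set
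\[ Y=A(\alpha)\cup A(\beta)\cup C(f^-)\cup C(f^+) \]
is a union of at most six root paths.

Suppose that $i\neq m$ and that the route of $e_i$ avoids $Y$. For each vertex $u$ of the route, $J(u)$ either lies in the open interval $(\alpha,\beta)$ or is disjoint from $[\alpha,\beta]$. Since $e_i$ crosses $e_m$, the ends of the route are of different kinds. So some edge $f$ of the route joins vertices of different kinds. It is a non-tree edge, and $I(f)$ contains exactly one of $\alpha$ and $\beta$. Hence the route touches one of $I(f^-)$ and $I(f^+)$, and by Lemma~\ref{le:separation}(a) that interval encloses the route. In particular, it contains $[\pos(v_i),\pos(w_i)]$. Thus it is $I(f^-)$ if $i<m$ and $I(f^+)$ if $i>m$, and in both cases it contains $\pos(v_t)$.

Since $I(f^-)$ and $I(f^+)$ are disjoint, it follows that $Y$ meets the routes of all edges $e_i$ with $i<m$, or the routes of all edges $e_i$ with $i>m$. In either case $Y$ meets at least $m-1$ routes. Lemma~\ref{le:count} gives $m-1\leq 6N$, and so $t\leq 12N+2$.

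\smallskip
{\em Parent--child edges.} Let $x$ have level $j-1$. Let $e_i=v_iw_i$, for $i=1,\dots,t$, be a twist in which $v_i\in B(x)$ and $w_i$ has node $(j,I_i)$. We count separately the edges with $v_i<_\sigma w_i$ and those with $w_i<_\sigma v_i$.

Suppose first that the endpoints appear in the order $v_1,\dots,v_t,w_1,\dots,w_t$. Then $\pos(v_i)\leq\pos(v_t)<\min I_i$ for each $i$. By Lemma~\ref{le:neighbour}, every $v_i$ belongs to $A(\pos(v_t))$. Hence $t\leq N$.

Suppose now that they appear in the order $w_1,\dots,w_t,v_1,\dots,v_t$. Then
\[ \min I_1\leq\dots\leq\min I_t<\pos(v_1)<\dots<\pos(v_t). \]
Let $I=I_t$. Lemma~\ref{le:neighbour} gives $\pos(v_i)\in I_i$ for each $i$. It also gives $[\min I,\pos(v_t)]\subseteq I$, so $\pos(v_i)\in I$. Thus $I\subseteq I_i$ by~(\ref{eq:laminar}). If $I_i\neq I$, then $I$ does not enclose $S(w_i)$, by the minimality of $I_i=h_j(S(w_i))$, whereas $v_i$ touches $I$. Such an edge straddles $I$, and there are at most $2N$ of them.

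Consider the edges with $I_i=I$. Their endpoints $w_i$ lie in the block of one child of $x$, so $\pos(w_i)$ decreases with $i$, while $\pos(v_i)$ increases. By~(\ref{eq:helly}), there is a number $\alpha$ between $\pos(v_i)$ and $\pos(w_i)$ for all these edges. At most $N$ of them have a route that meets $A(\alpha)$.

For each remaining edge $e_i$, Lemma~\ref{le:separation}(b) gives a non-tree edge $f_i$ with both ends on the route of $e_i$ and with $\alpha\in I(f_i)$. Every vertex of the route has depth at most $\dep(v_i)+r<3rj+r$, so $I(f_i)\in\II_j$. An end $u_i$ of $f_i$ other than $v_i$ belongs to $S(w_i)$. The vertex $u_i$ is enclosed by $I$, and it touches $I(f_i)$ without being enclosed by it. Hence $I(f_i)\subsetneq I$. The intervals $I(f_i)$ all contain $\alpha$, so they form a chain; let $I^*$ be the largest. Each of the stars $S(w_i)$ touches $I^*$. None is enclosed by $I^*$, because $I^*\in\II_j$ and $I^*\subsetneq I=h_j(S(w_i))$. So the remaining edges all straddle $I^*$, and there are at most $2N$ of them.

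Altogether, a twist has at most $N+(2N+N+2N)=6N$ parent--child edges with host $x$.

\smallskip
{\em Sibling edges.} Again let $x$ have level $j-1$. Let $e_i=v_iw_i$, for $i=1,\dots,t$, be a twist in which $v_i$ has node $(j,I_i)$ and $w_i$ has node $(j,I'_i)$. The intervals $I_i$ and $I'_i$ are distinct, and they intersect because $S(v_i)$ and $S(w_i)$ do. Name the endpoints so that $I'_i\subsetneq I_i$. Then $\min I_i<\min I'_i$, and so $v_i<_\sigma w_i$. We can thus index the edges so that the endpoints appear in the order $v_1,\dots,v_t,w_1,\dots,w_t$. This gives
\[ \min I_1\leq\dots\leq\min I_t\leq\min I'_1\leq\dots\leq\min I'_t. \]
Let $I=I_t$. Since $I'_t\subseteq I$, every point $\min I'_i$ belongs to $I$. By~(\ref{eq:laminar}) we get $I'_i\subseteq I\subseteq I_i$ for each $i$. If $I_i\neq I$, then $I$ encloses $S(w_i)$ but not $S(v_i)$. Such an edge straddles $I$, and there are at most $2N$ of them.

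Among the edges with $I_i=I$, the value $\pos(v_i)$ decreases with $i$, while $\min I'_i$ does not decrease. By~(\ref{eq:helly}), there is a number $\alpha$ between $\pos(v_i)$ and $\min I'_i$ for all these edges. By Lemma~\ref{le:neighbour}, each of them satisfies $v_i\in A(\alpha)$ or $\alpha\in I'_i$. The first alternative holds for at most $N$ edges. For the other edges the intervals $I'_i$ form a chain; let $I^*\subsetneq I$ be the largest. For each of these edges, $I^*$ encloses $S(w_i)$ but not $S(v_i)$, so there are at most $2N$ of them. Altogether $t\leq 2N+N+2N=5N$, as required.
\end{proof}

{\bf Surface construction.} Now let $H$ have Euler genus $g\geq 1$. We cut the surface open, apply the planar construction, and then rearrange the few parts of the ordering that lie along the cut.

Take a cellular embedding of $H$ in a surface of Euler genus $g$ (see~\cite{MT}), and a BFS tree $T$ of $H$ with root $s$ and depth function $\dep$. The duals of the non-tree edges form a connected spanning subgraph of the dual graph. Choose a spanning tree of this subgraph, and let $L$ be the set of non-tree edges whose duals are not in it. By Euler's formula $|L|=g$. The embedded graph $T\cup L$ has a single face, which is an open disc. Let $Z$ be the subgraph formed by $L$ and the paths of $T$ from $s$ to the ends of the edges in $L$. Then $Z$ has at most $2g$ vertices of each depth, and each of its vertices other than $s$ has degree at least $2$ in $Z$. Since $Z$ arises from $T\cup L$ by repeatedly deleting leaves, it too has a single face, which is an open disc.

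Cutting the surface along $Z$ yields a plane graph whose outer face is bounded by a cycle $W$, a copy of the facial walk of $Z$. This cycle has two copies of each edge of $Z$ and one or more copies of each vertex of $Z$. All other vertices and edges of $H$ have a single copy, which we identify with the original. Each copy of a vertex inherits its value of $\dep$.

Deleting the $2g$ copies of the edges of $L$ splits $W$ into $2g$ paths, some of which may be single vertices. Each path is a copy of a walk in $T$ that never immediately retraces an edge, except possibly at $s$. Once such a walk moves from a parent to a child, it can only continue downwards. Hence along each path $\dep$ first decreases and then increases, where either phase may be empty. Call the unique vertex of minimum depth the \emph{top} of the path.

Add a vertex $s^+$ in the outer face, and join it to each top $z$ by a new path with $\dep(z)+1$ edges. Let $H^+$ be the resulting plane graph. Let $T^+$ consist of the new paths, the $2g$ paths of $W$, and the edges of $T$ that are not in $Z$. Assign depth $\dep(u)+1$ to every copy of a vertex $u$ of $H$, and assign to every new vertex its distance from $s^+$ along its path. Each edge of $T^+$ joins consecutive depths, and each vertex other than $s^+$ has exactly one neighbour of smaller depth in $T^+$. Moreover, no edge of $H^+$ changes the depth by more than $1$. So $T^+$ is a BFS tree of $H^+$ with these depths. Let $Q$ be the set of vertices on $W$ or on a new path. It is a union of at most $4g$ root paths of $T^+$.

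Call a vertex of $G$ \emph{special} if its star meets $V(Z)$, and let $G'$ be obtained from $G$ by deleting the special vertices. The routes of the edges of $G'$ avoid $V(Z)$, so they form an $(r,c)$-routing of $G'$ in $H^+$. Apply the planar construction to $G'$, $H^+$, and $T^+$. From now on, depths, bands, $h_j$, $\TT$, and $\sigma$ refer to this application, as do the stars of the vertices of $G'$. A special vertex is placed in the band given by the depth of its copies, so adjacent vertices of $G$ still lie in equal or consecutive bands. The stars of the special vertices in one band span at most $5r$ depths. Therefore
\begin{equation} \label{eq:special}
\text{each band has at most $5r\cdot 2g\cdot c\leq 2gN$ special vertices.}
\end{equation}

The \emph{main nodes} of $\TT$ are the root and the nodes $(j,h_j(\{u\}))$ such that $u\in Q$ has depth $3rj+r$. Each level has at most $4g$ main nodes.

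\begin{lemma} \label{le:main-nodes}
The parent of a main node other than the root is a main node. If a vertex $w$ of $G'$ in band $j\geq1$ has a special neighbour in $G$, then the parent of the node of $w$ is a main node.
\end{lemma}

\begin{proof}
Let $j\geq 1$, and let $X\subseteq V(H^+)$ be a connected set that meets $Q$ and whose vertices all have depth at least $3r(j-1)+r=3rj-2r$. Extend $X$ by following $T^+$ from a vertex of $X\cap Q$ to its ancestor $u'\in Q$ of depth exactly $3r(j-1)+r$. By~(\ref{eq:deep}), $h_{j-1}(X')=h_{j-1}(\{u'\})$ for every non-empty $X'\subseteq X$. By~(\ref{eq:parent}), the parent of $(j,h_j(X'))$ is then a main node.

For the first statement, take $X=X'=\{u\}$, where $u\in Q$ defines the given main node. For the second, note that $w$ is at distance less than $2r$ from $V(Z)$ in $H$. A shortest path from $w$ to $V(Z)$ gives a path of the same length in $H^+$ from $w$ to $Q$. Take $X'=S(w)$, and let $X$ be the union of $S(w)$ and this path.
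\end{proof}

For a main node $x$, the \emph{segment} $\Sigma(x)$ is obtained from $\sigma(x)$ by deleting $\sigma(y)$ for every main child $y$ of $x$. By Lemma~\ref{le:main-nodes}, the main nodes form a subtree of $\TT$ containing the root, so the segments partition $V(G')$. The block of a main node lies in its own segment, and the block of any other node lies in the segment of its nearest main ancestor.

Let $U_j$ list first the special vertices of band $j$, in any order, and then the segments of the main nodes of level $j$, one segment after another. The vertex ordering of $G$ is
\[ \sigma^*=U_0,U_1,U_2,\dots. \]
Since $(776g+47)N\leq 5000(g+1)rc$, the next lemma completes the proof of Theorem~\ref{th:main}.

\begin{lemma} \label{le:surface}
Every twist of $G$ in $\sigma^*$ has at most $(776g+47)N$ edges.
\end{lemma}

\begin{proof}
Let $M$ be a twist, and let $U_m$ contain the last of the left endpoints of its edges. Then each edge of $M$ has its left endpoint in some $U_i$ with $i\leq m$ and its right endpoint in some $U_{i'}$ with $i'\geq m$. We divide $M$ into three parts.

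\smallskip
{\em Edges with a special endpoint.} By Lemma~\ref{le:main-nodes}, a vertex in band $i$ with a special neighbour lies in $U_{i-1}$ or $U_i$. So an edge with a special endpoint in band $j$ has both endpoints in $U_{j-2},\dots,U_{j+1}$. If the edge is in $M$, then $m-1\leq j\leq m+2$. By~(\ref{eq:special}), the matching $M$ has at most $8gN$ such edges.

\smallskip
{\em Edges within a segment.} Each segment is consecutive in $\sigma^*$, so the edges of $M$ that have both endpoints in one segment all lie in the same segment. On that segment $\sigma^*$ agrees with $\sigma$. By Lemma~\ref{le:planar}, there are at most $47N$ such edges.

\smallskip
{\em Edges between segments.} Let $e\in M$ join two distinct segments. It is not an intra-block edge. If it is a parent--child edge, then the child is a main node, and we charge $e$ to the child. If it is a sibling edge, then at least one of the two siblings is a main node. We charge $e$ to that sibling, choosing the one with the smaller interval if both are main.

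Suppose that $e$ is charged to $y=(j,I)$, and let $x$ be the parent of $y$, which is also a main node. One endpoint of $e$ is in $B(y)$. The other is either in the block of a main sibling of $y$ whose interval strictly contains $I$, or in $\Sigma(x)$. In particular, both endpoints lie in $U_{j-1}$ or $U_j$, and so $j\in\{m,m+1\}$. Hence at most $8g$ nodes are charged.

Fix such a node $y=(j,I)$, with parent $x$. The edges charged to $y$ that lead to a main sibling are $j$-edges that straddle $I$. By Lemma~\ref{le:count} there are at most $2N$ of them. Write the other edges charged to $y$ as $v_iw_i$, for $i=1,\dots,t$, with $v_i\in\Sigma(x)$ and $w_i\in B(y)$. They form a twist in $\sigma^*$, where $\Sigma(x)$ precedes $\Sigma(y)$, and both segments are ordered as in $\sigma$. We can therefore index them so that
\[ v_1<_\sigma\dots<_\sigma v_t \qquad\text{and}\qquad w_1<_\sigma\dots<_\sigma w_t. \]
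Now $\sigma(y)$ is a consecutive part of $\sigma$ that contains every $w_i$ and no $v_i$. So the edges with $v_i$ before $\sigma(y)$ form a twist in $\sigma$, and so do the edges with $v_i$ after $\sigma(y)$. Lemma~\ref{le:planar} gives $t\leq 94N$. Thus at most $96N$ edges are charged to $y$.

\smallskip
Adding up the three parts, we get $|M|\leq 8gN+47N+8g\cdot 96N=(776g+47)N$.
\end{proof}

\end{document}
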